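\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\cN{\mathcal N}
\def\cJ{\mathcal J}
\def\bA{\mathbb A}
\def\ZZ{\mathbb Z}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}

\begin{document}

\title[Toroidalization in large characteristic]{Toroidalization of morphisms from $n$-folds to surfaces and 3-folds in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:X\to Y$ be a dominant morphism of nonsingular varieties over an algebraically closed field, where $\dim Y\le3$ and $X$ has any dimension. Suppose that $X$ is locally defined over $Y$ by equations of degree at most $d$ in $N$ variables. We prove that blow ups of nonsingular subvarieties above $X$ and $Y$ make $f$ toroidal, if the characteristic is zero or exceeds a constant $p_0(N,d)$. The constant does not depend on $Y$ or on the coefficients of the equations. Nothing is blown up above an open subset of $Y$ over which $f$ is smooth.
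\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p\ge0$, and let $f:X\to Y$ be a dominant morphism of nonsingular $k$-varieties. If $D_Y$ and $D_X=f^{-1}(D_Y)$ are simple normal crossings (SNC) divisors, $f$ is called \emph{toroidal} when $f^*\Omega^1_Y(\log D_Y)$ is a subbundle of $\Omega^1_X(\log D_X)$. Such a morphism is log smooth, and is given by monomials \'etale locally \cite{K1}. A \emph{toroidalization} of $f$ is a commutative diagram
$$
\begin{array}{ccc}
X_1&\stackrel{f_1}{\longrightarrow}&Y_1\\
\downarrow&&\downarrow\\
X&\stackrel{f}{\longrightarrow}&Y
\end{array}
$$
in which $f_1$ is toroidal and both vertical arrows are sequences of blow ups of nonsingular subvarieties. Its existence in characteristic zero is asked in Problem 6.2.1 of \cite{AKMW}.

In characteristic zero, Cutkosky toroidalized morphisms from 3-folds to surfaces in \cite{C2}, and gave a shorter proof in \cite{C4}. He treated morphisms of 3-folds in \cite{C3}. Strongly prepared morphisms from $n$-folds to surfaces are treated in \cite{CK}. In all dimensions there are local solutions \cite{C1}, \cite{BB}, and solutions which allow more general modifications \cite{AK}, \cite{ATW2}. In positive characteristic, wild ramification is an obstruction already for curves. Cutkosky and Piltant \cite{CP} treated tamely ramified morphisms of surfaces.

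Say that $f$ has \emph{type} $(N,d)$ if $X$ is covered by open sets of the following kind. Each is isomorphic over $Y$ to an open subscheme of a closed subscheme of $\bA^N\times Y_0$, where $Y_0\subset Y$ is affine and open, and the closed subscheme is defined by polynomials of degree at most $d$ with coefficients in $\cO(Y_0)$. No condition is put on the coefficients. Every morphism has some type. Our main result, Theorem \ref{main}, is as follows.

\medskip
\emph{If $f$ has type $(N,d)$, $\dim Y\le3$, and $p=0$ or $p>p_0(N,d)$, then $f$ has a toroidalization. If $f$ is smooth over a dense open set $U\subset Y$, then all centers can be taken over $Y\setminus U$, and the final SNC divisors are the preimages of $Y\setminus U$.}
\medskip

The toroidalization theorem of \cite{C4} is the case $p=0$, $\dim X=3$, $\dim Y=2$. For projective morphisms with equidimensional fibers, the bound depends only on $\dim X$ and the degree of the generic fiber (Corollary \ref{flat}). Reducing a toroidalization modulo $p$ does not give these statements. It gives a bound depending on all of $f$, whereas the morphisms of a given type do not form a bounded family, and their discriminants can be arbitrary hypersurfaces in characteristic $p$.

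Some bound on $p$ is necessary, and the theorem for $\dim Y=4$ would contain embedded resolution in 4-folds of characteristic $p$ (Remark \ref{sharp}). We do not compute $p_0$. We also do not know if the degree of the generic fiber suffices when the fibers are not equidimensional.

As in the algorithm proposed by Matsuki \cite{Ma}, we blow up a center in $Y$ and then principalize its ideal on $X$. Principalization on $X$ is not available in general, and one must also show that the process ends. We handle both points with a single algorithm, which principalizes the ideal of $X$ in an ambient variety that is log smooth over $Y$ (Section \ref{runs}). It can fail, but it commutes with base change and can be interrupted and resumed. Each suitable blow up of $Y$ advances the algorithm, and the effect on $X$ is realized by blow ups of nonsingular subvarieties (Section \ref{lifting}). In Section \ref{bound} we apply the algorithm to the universal equations of type $(N,d)$. This produces $p_0$, and an ideal $\fa$ on $Y$ such that the algorithm succeeds once $\fa$ is invertible and monomial. In Section \ref{target} we principalize $\fa$ by blow ups which can be lifted to $X$. This is a problem in characteristic $p$ with no bound on multiplicities, and it is the only place where $\dim Y\le3$ is used. The theorems are stated and proved in Section \ref{final}.

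Several ingredients are borrowed. Submonomial centers and principalization by relative logarithmic derivations are due to Abramovich, Temkin and W{\l}odarczyk \cite{ATW1}, \cite{ATW2}; see also \cite{BB}. Their algorithm takes roots of monomials, which we avoid by means of W{\l}odarczyk's homogenized ideal \cite{W}. We quote their monomialization theorem. The invariant of Section \ref{target} is an order along strata, like $\sigma_D$ in \cite{C4}, and our terminal points resemble the 3-prepared points of \cite{C4} and Abhyankar's good points \cite{Ab}. That section uses Hironaka's polygon \cite{H2}, \cite{H3} and a form of Moh's estimate \cite{Mo}.

The principal notions are center (Definition \ref{center}), state (Definition \ref{state}), run (Definition \ref{run}), permissible center (Definition \ref{perm}) and terminal point (Definition \ref{term}).

\section{Centers and their blow ups}

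A \emph{toroidal variety} is a fine and saturated log scheme which is separated, of finite type and log smooth over $k$. It may be disconnected. It is normal, and its log structure consists of the functions which are invertible off a divisor, the \emph{boundary} \cite{K2}. We call these functions \emph{monomials}. An ideal is monomial if it is locally generated by monomials; the zero ideal is allowed. Local statements refer to the \'etale topology, points are closed unless said otherwise, and base changes are saturated.

A \emph{log modification} is a composite of normalized blow ups of nowhere zero monomial ideals. Log modifications are log \'etale and stable under base change \cite{Ni}. On a nonsingular variety with SNC boundary, finitely many locally defined nonzero monomial ideals can be made invertible by blowing up closures of strata \cite{Go}.

Let $V\to B$ be a log smooth morphism of toroidal varieties. Write $\Omega_{V/B}$ for the locally free sheaf of log differentials, and $\Theta_{V/B}$ for its dual. Monomial ideals are stable under $\Theta_{V/B}$. Functions $x_1,\dots,x_s$ vanishing at $P$ are \emph{independent} over $B$ if their differentials are linearly independent in $\Omega_{V/B}\otimes k(P)$. Then $V\to B\times\bA^s$ is log smooth at $P$. By the chart theorem \cite[3.5]{K1}, $V$ is locally $W\times\bA^s$, where $W=V(x)$ is log smooth over $B$. A closed subscheme locally of this form is a \emph{submanifold} over $B$. If no $B$ is named or understood, $B=\operatorname{Spec}k$.

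\begin{Definition}\label{center}
A center over $B$ is an ideal $A\subset\cO_V$ which near each point of $V(A)$ has the form $(x_1,\dots,x_s)+\cN$, with the $x_i$ independent over $B$ and $\cN$ monomial. Its blow up $V'$ is the normalized blow up, whose boundary is the preimage of the union of $V(A)$ and the old boundary. We write $e$ for a local generator of $A\cO_{V'}$, and $I/e$ for $e^{-1}I\cO_{V'}$ when $I\subset A$.
\end{Definition}

\begin{Lemma}\label{charts} Let $A$ be a center over $B$.
\begin{enumerate}
\item $V'$ is log smooth over $B$. Its formation commutes with base change and with log \'etale maps to $V$.
\item $\Omega_{V'/B}$ is generated by $\Omega_{V/B}$ and the forms $dx_i/e$. Hence every $\theta\in\Theta_{V/B}$ with $\theta(A)\subset A$ lifts to $\Theta_{V'/B}$.
\item If $y_1,\dots,y_r\in A$ are independent, then the $y_j/e$ are independent along their common zero set. The restriction of $A$ to $V(y)$ is a center, with blow up $V(y/e)$.
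\item If $Z\subset A$ is another center, then $Z/e$ is a center. Its blow up is the normalized blow up of $ZA$, so is also obtained by blowing up $Z$ and then $A$. If locally $A$ is the sum of $Z$ and a monomial ideal, it is a log modification of the blow up of $Z$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $V=W\times\bA^s$. The chart on which $e$ is a monomial $u\in\cN$ is the product of a chart of the log blow up of $W$ along $\cN$ and an affine space with coordinates $x_i/u$. The chart on which $e=x_1$ is the product of a chart of the log blow up of $W\times\bA^1$ along $(x_1)+\cN$ and an affine space with coordinates $x_i/x_1$, $i>1$. Here $x_1=0$ has been added to the boundary of $W\times\bA^1$. This gives (1) and (2). It also gives (3), because the $y_j$ can be taken among the $x_i$ by Nakayama's lemma.

If a monomial $u$ lies in $Z$, then $u/e$ is regular, and is therefore a monomial. Together with (3), this shows that $Z/e$ is a center. Both orders of blowing up give the normalized blow up of $ZA$, with the same boundary. In the last case $A$ becomes monomial on the blow up of $Z$.
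\end{proof}

\begin{Lemma}\label{smooth}
Let $X$ be nonsingular with SNC boundary, and let $X'\to X$ be a composite of blow ups of centers with nowhere dense zero sets. There is a log modification $X_1\to X'$ such that $X_1$ has SNC boundary and $X_1\to X$ is a sequence of blow ups of nonsingular subvarieties. These lie over the image of the boundary of $X'$.
\end{Lemma}

\begin{proof}
By induction and Lemma \ref{charts}(1), it suffices to treat one center $A$. After blowing up strata, $A$ is locally $(x,m)$, where $m$ is a monomial or zero. An irreducible component of $V(A)$ is then locally $V(x)$, or $V(x,u)$ where $u$ is the equation of a boundary component and divides $m$. So it is nonsingular and makes SNCs with the boundary. Blow it up. The center $A/e$ has the same local form, and the sum of its multiplicities along the components of its zero set is smaller. By Lemma \ref{charts}(4), its blow up is a log modification of that of $A$. Continue until the center is the unit ideal.
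\end{proof}

\section{Relative principalization}\label{runs}

The characteristic is arbitrary in this section and the next. Fix a log smooth morphism $V\to B$ of relative dimension $n$, and put $\Theta=\Theta_{V/B}$.

An ideal $I$ has \emph{rank at least $s$} if it contains $s$ independent functions $x_1,\dots,x_s$ near each point of $V(I)$. In that case let $\Delta_sI$ be its Jacobian extension, generated by $I$ and the $(s+1)\times(s+1)$ determinants $\det(\theta_ig_j)$ with $\theta_i\in\Theta$, $g_j\in I$. If $\Theta_0\subset\Theta$ is the sheaf of derivations killing $x_1,\dots,x_s$, then
$$
\Delta_sI=I+\Theta_0(I).
$$
Thus $\Delta_s$ adjoins the first derivatives along $V(x)$. It commutes with base change and log \'etale pullback. A derivation in $\Theta$ which preserves $I$ also preserves $\Delta_sI$.

A \emph{list} at $P\in V$ is a finite increasing sequence of ideals of $\cO_{V,P}$, each labelled by a word in the positive integers. An ideal whose word has $s$ even letters must have rank at least $s$. To \emph{reduce} a list, first delete its unit ideals. Then repeat the following operation for as long as it applies. Let $I$ be the last ideal, with word $\omega$ having $s$ even letters. If $\Delta_s^bI=\cO_{V,P}$ for some $b$, take the least such $b$ and put
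\begin{equation}\label{TK}
T=\Delta_s^{b-1}I,\qquad K=\sum_{j=0}^{b-1}T^j\,\Delta_s^jI.
\end{equation}
Append $K$ with the word $(\omega,2b-1)$, and then $T$ with the word $(\omega,2b)$.

We have $I\subset K\subset T\ne\cO_{V,P}$, and $T$ has rank at least $s+1$ because $\Delta_sT=\cO_{V,P}$. So the process stops. If the reduced list ends with the ideal $I$ and the word $\omega$, put
$$
C_P=\bigcup_j\Delta_s^jI\ne\cO_{V,P},
$$
and call $(\omega,\infty)$ the \emph{address} of $P$. Addresses are ordered lexicographically. The empty list has the least address, $0$.

\begin{Definition}\label{state}
The state of an ideal $I\subset\cO_V$ assigns to each $P$ the reduction of the list consisting of $I_P$, with the empty word.

Given such a family of lists, let $A$ be a center over $B$ such that $A_P$ is the sum of $C_P$ and a monomial ideal for all $P\in V(A)$. The step with center $A$ produces a family of lists on the blow up of $A$: pull back the ideals, divide them by $e$, and reduce.

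A state is a family obtained from the state of an ideal by steps, base changes and log \'etale pullbacks.
\end{Definition}

Steps preserve the rank conditions by Lemma \ref{charts}(3). The first entries of the lists form a sheaf of ideals, which is divided by $e$ at each step. The subscheme it defines is the \emph{support} of the state.

\begin{Lemma}\label{lists} Every state has the following properties.
\begin{enumerate}
\item Extend the list at $P$ to a list of sheaves. At all points $P'$ near $P$, its stalk reduces to the list at $P'$.
\item Let $I$ and $K$ be entries with words $\omega$ and $(\omega,2b-1)$, where $\omega$ has $s$ even letters. Then $K\subset\Delta_s^{b-1}I$. This remains true after the division by $e$ in a step.
\item All words have length at most $n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Suppose that $K$ and $T$ are appended at $P$. At a nearby point, either $T$ is proper and the same operation is performed, or $T$ and $K$ are unit ideals and are deleted. So reducing first at $P$ does not alter the reduction at nearby points. Now induct on the construction of the state, noting that the stalk of the list at $P$ is already reduced at nearby points of $V(C_P)$.

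(2) Consider the moment at which $K$ and $T$ are created. Let $\mathfrak g=T\Theta_0$. It preserves $T$. By the Leibniz rule and $\Delta_s^bI=\cO$, it preserves $K$. The Leibniz rule also shows, by induction on $j$, that
\begin{equation}\label{gen}
K=(\delta_1\cdots\delta_jg\mid g\in I,\ \delta_i\in\mathfrak g,\ 0\le j\le b-1).
\end{equation}
As long as $K$ remains on the list, all later entries are derived from $K$ and $T$ by sums, products, Jacobian extensions and divisions by monomials. So $\mathfrak g$ preserves them, and preserves the center of each step. By Lemma \ref{charts}(2) it lifts through all these steps. It also lifts through base changes and log \'etale maps.

Let $\rho$ be the product of the monomials $e$ of these steps. Since $\mathfrak g$ preserves $(\rho)$, formula (\ref{gen}) holds for $K/\rho$ and $I/\rho$. Moreover $\mathfrak g$ is tangent to $V(x_1/\rho,\dots,x_s/\rho)$. Hence $K/\rho\subset\Delta_s^{b-1}(I/\rho)$.

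(3) Keep this notation, and let $P$ be the point at which $K$ was created. Suppose that $T$ is later deleted at $P'$, while $K$ remains. Choose $z\in T$ and $\theta\in\Theta_0$ with $\theta z$ a unit at $P$. Choose $t\in T$ with $t/\rho$ a unit at $P'$. The derivation $\delta=t\theta\in\mathfrak g$ has value zero at $P$. Its lift has nonzero value at $P'$, since it pairs to a unit with the regular log form
$$
dz/\rho=d(z/\rho)+(z/\rho)\,d\log\rho .
$$
The map from the log tangent space at $P'$ to that at $P$ sends values of lifts to the original values. So if some derivations have independent values at $P$ and lift to $P'$, then they and $\delta$ have independent values at $P'$.

Now let $I$ be the last entry at some stage of a reduction, with a word having $r$ odd and $s$ even letters. Apply the preceding argument to each odd letter in turn. We obtain $r$ derivations with independent values which preserve $I$. Their values kill the differentials of $s$ independent elements of $I$. Thus $r+s\le n$.
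\end{proof}

\begin{Lemma}\label{address}
Addresses lie in a well ordered set and are upper semicontinuous. Near a point $P$ of the support, the points with the same address as $P$ are those of $V(C_P)$, and their ideals $C$ are the stalks of $C_P$. A step does not raise addresses. Above a point $P$ of its center, it lowers the address exactly where $C_P/e$ is the unit ideal.
\end{Lemma}

\begin{proof}
Well ordering follows from Lemma \ref{lists}(3). Take the list at $P$ and either pass to a nearby point or divide by $e$. We claim that the address drops if reduction then changes the list. If nothing is deleted, the letter $\infty$ is replaced by an integer. If the first deleted entry has the word $(\omega,2b)$, the new address begins with $(\omega,2b-1)$. If it has the word $(\omega,2b-1)$, the new address begins with $(\omega,2b')$ for some $b'<b$, by Lemma \ref{lists}(2). This proves the claim.

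At a nearby point, the list changes exactly when $C_P$ becomes the unit ideal. For a step, let $I$ be the last entry, with independent elements $x_1,\dots,x_s$. The center restricts on $V(x)$ to a center stable under all relative derivations, hence to a monomial ideal. So $V(x/e)\to V(x)$ is log \'etale, and $\bigcup_j\Delta_s^j(I/e)=C_P/e$. Thus the list changes exactly when $C_P/e$ is the unit ideal.
\end{proof}

\begin{Definition}\label{run}
A time is an ideal $\tau$ locally generated by one monomial or by zero. The run of a state to time $\tau$ is the following process. Stop if the support misses $V(\tau)$. Otherwise consider the points of $V(\tau)$ whose address is maximal on $V(\tau)$. Let $A$ be the ideal with stalk $C_P+\tau$ at these points, which is the unit ideal elsewhere. If $A$ is not a center over $B$, the run fails. If it is, perform the step with center $A$, replace $\tau$ by $\tau/e$, and repeat.

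The run succeeds if it does not fail. The run to time $(0)$ is the complete run.
\end{Definition}

By Lemma \ref{address}, $A$ is coherent. Since $C_P/e+\tau/e$ is the unit ideal, each step lowers the maximal address on $V(\tau)$. So runs are finite. After empty steps are omitted, the steps of a run commute with base change and log \'etale pullback. In particular, success is preserved by these operations, and it is a local condition on $V$.

\begin{Lemma}\label{resume}
Let $\pi$ be an invertible monomial ideal and $\tau$ a time. If the run of $\cS$ to time $\pi\tau$ succeeds, then so do its run to time $\pi$ and the run of the resulting state to time $\tau$.
\end{Lemma}

\begin{proof}
We induct on the maximal address $\lambda$ on $V(\pi\tau)$, the case $\lambda=0$ being trivial. Let $A$ be the first center of the run to time $\pi\tau$. Then $A_1=A+\pi$ is a center. Unless it is the unit ideal, it is the first center of the run to time $\pi$. Perform this step, with exceptional equation $e_1$, to obtain a state $\cS_1$.

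Put $A_2=A/e_1$ and $\pi_1=\pi/e_1$. These ideals have disjoint zero sets. By Lemmas \ref{charts}(4) and \ref{address}, $A_2$ is a center, it has stalks $C+\tau$ along its zero set, and this set consists of the points of $V(\pi_1\tau)$ with address $\lambda$. Perform the step with center $A_2$, with exceptional equation $e_2$, to obtain $\cS_2$.

By Lemma \ref{charts}(4), $\cS_2$ is the pullback under a log modification of the result of the step with center $A$. So its run to time $\pi_1\cdot(\tau/e_2)$ succeeds, and involves only addresses below $\lambda$. By induction we can run $\cS_2$ to time $\pi_1$ and then to time $\tau/e_2$.

The run to time $\pi_1$ takes place over $V(\pi_1)$, so it commutes with the blow up of $A_2$. Performed on $\cS_1$, it finishes the run of $\cS$ to time $\pi$. The step with center $A_2$, followed by the run to time $\tau/e_2$, is then the run of the result to time $\tau$.
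\end{proof}

\section{Lifting blow ups of the target}\label{lifting}

Let $f:X\to Y$ be a dominant morphism of nonsingular varieties, both with empty boundary. Let $\cS^f$ be the state of the ideal of the graph of $f$, on $X\times Y\to Y$.

\begin{Definition}\label{perm}
A toroidal variety $B$ with a morphism to $Y$ is good if the complete run of the base change $\cS^f_B$ succeeds.

Let $Y'$ be a toroidal variety over $Y$. Let $Z$ be a center on $Y'$ which is locally $(y_1,\dots,y_r,m)$, where $r\ge1$, the $y_j$ are independent, and $m$ is a monomial or zero. A slice of $Z$ is a local submanifold $V(y)$ given by such generators. The center $Z$ is permissible if every point of $V(Z)$ lies on a good slice.
\end{Definition}

\begin{Lemma}\label{key}
Let $\cS$ be a state on $V\to B$ whose support $X'$ is a submanifold over $k$. Let $Z$ be a center on $B$ of the above form, with blow up $B'$. Suppose that every point of $V(Z)$ lies on a slice $H$ such that the run of $\cS_H$ to time $(m)$ succeeds. Then the run of $\cS_{B'}$ to time $Z\cO_{B'}$ succeeds. The resulting support is a submanifold over $k$, and is obtained from $X'$ by blowing up centers which lie over $V(Z)$.
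\end{Lemma}

\begin{proof}
First work locally on $B$, with a fixed slice $H$. Let $W_0=V_H,W_1,\dots$ be the varieties of the run over $H$. Put $V_0=V$. Given $V_i$ containing $W_i$ as a submanifold, let $A_i\subset\cO_{V_i}$ be the preimage of the center used on $W_i$. It is a center over $k$. Let $V_{i+1}$ be its blow up. If $\rho$ is the product of the exceptional equations on $V_i$, then $W_i=V(y/\rho)$ by Lemma \ref{charts}(3). Moreover $A_i$ contains the center
$$
Z_i=(y/\rho,m/\rho).
$$
Let $h:V_i'\to V_i$ be the blow up of $Z_i$, and $\tau_i=Z_i\cO_{V_i'}$. The charts show that $V(\tau_i)\to V(Z_i)$ is a projective bundle, and that $V_0'=V_{B'}$.

Suppose that $V_i'$ is log smooth over $B'$. We claim that on $V(\tau_i)$ there is an isomorphism, compatible with $d$,
\begin{equation}\label{omega}
h^*\bigl(\Omega_{W_i/H}|_{V(Z_i)}\bigr)\cong\Omega_{V_i'/B'}|_{V(\tau_i)} .
\end{equation}
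In $\Omega_{V_i'/B'}$ we have $dy_j=0$, and hence
$$
d(y_j/\rho)=-(y_j/\rho)\,d\log\rho .
$$
This form vanishes on $V(\tau_i)$, so the map in (\ref{omega}) is defined. Its quotient by a generator of $\tau_i$ is a multiple of $d\log\rho$, so the map is surjective by Lemma \ref{charts}(2). Both sides are locally free of the same rank, which proves (\ref{omega}).

We show by induction that $V_i'$ is the $i$-th variety of the run over $B'$, that $\tau_i$ is the remaining time, and that along $V(\tau_i)$ the lists modulo $\tau_i$ are the pullbacks of the lists on $W_i$ modulo $m/\rho$, with the same words. This is clear for $i=0$. If it holds for $i$, the next ideal of the run is $A_i\cO_{V_i'}$. If the center on $W_i$ is $(x)+\cN$, this ideal is $(x)+\cN+\tau_i$, and it is a center over $B'$ by (\ref{omega}). Its blow up is $V'_{i+1}$ by Lemma \ref{charts}(4).

For an entry $I$, the ideal $I+\tau_i$ is extended from the preimage in $\cO_{V_i}$ of the corresponding ideal on $V(Z_i)$. This relation survives division by $e$. Finally, reduction modulo a time $\tau$ uses only the ideals modulo $\tau$ and the map $d:\cO/\tau\to\Omega/\tau\Omega$. So by (\ref{omega}) for $i+1$, the relation survives reduction. This completes the induction, and the run over $B'$ succeeds.

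Since $V(\tau_i)\to V(Z_i)$ is faithfully flat, $A_i$ is determined by $A_i\cO_{V_i'}$. Index the steps by their addresses. Then the $V_i$ and $A_i$ are independent of $H$, and they glue over $B$.

Let $I$ be the ideal of $X'$. Each $A_i$ contains $I/\rho$. By Lemma \ref{charts}(3), the subschemes $V(I/\rho)\subset V_i$ are submanifolds, and each is the blow up of a center on the preceding one. At the end of the run $V(I/\rho)$ misses $V(Z_i)$. So $h$ identifies it with the final support.
\end{proof}

\begin{Proposition}\label{lift}
Let $Y'\to Y$ be a composite of log modifications and blow ups of permissible centers. If $Y'$ is good, there is a composite $X'\to X$ of blow ups of centers with nowhere dense zero sets such that $f$ induces a log smooth morphism $X'\to Y'$. The boundary of $X'$ is the preimage of that of $Y'$.
\end{Proposition}

\begin{proof}
We carry a state along the sequence, starting with $\cS^f$. At a log modification we change base, which replaces the support by a log modification. At the blow up of $Z$ we change base and run to the time given by $Z$.

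Let $B$ be good, and map to the current target. The base change to $B$ of the current state arises from $\cS_B^f$ by successive runs to invertible monomial times. By Lemma \ref{resume} with $\tau=(0)$, its complete run succeeds, and so does its run to any time. Taking $B$ to be a good slice, we see that Lemma \ref{key} applies at each blow up.

We obtain a state on some $V\to Y'$ whose complete run succeeds. Its support $X'$ is a submanifold over $k$, obtained from $X$ in the required way. All steps took place over the boundary of the target, so the boundary of $X'$ is the preimage of that of $Y'$.

Let $P\in X'$. The complete run ends with empty support, so $P$ lies in one of its centers. Let $(x)+\cN$ be the first such center; the earlier steps are isomorphisms near $P$. This center contains the ideal of $X'$, which is generated by functions $g_j$ independent over $k$. Elements of $\cN$ have zero log differential at $P$. So in $\Omega_{V/k}\otimes k(P)$ the $dg_j$ lie in the span of the $dx_i$. This span injects into $\Omega_{V/Y'}\otimes k(P)$. Thus the $g_j$ are independent over $Y'$, and $X'\to Y'$ is log smooth at $P$.
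\end{proof}

\section{The bound on the characteristic}\label{bound}

We use the following case of the monomialization theorem \cite[Theorem 3.6.13]{ATW2}, combined with resolution of singularities \cite{H1}.

\begin{Theorem}\label{mono}
In characteristic zero, let $W\to B$ be a log smooth morphism of toroidal varieties, and let $J\subset\cO_W$ be an ideal stable under $\Theta_{W/B}$. There is a projective birational morphism $B'\to B$, where $B'$ is nonsingular and has an SNC boundary containing the preimage of that of $B$, such that $J\cO_{W_{B'}}$ is monomial.
\end{Theorem}

Fix $N$, $d$ and $c\le N$. Let $E$ be the affine space of $c$-tuples of polynomials of degree at most $d$ in $N$ variables. A morphism $B\to E$ defines an ideal on $\bA^N\times B$, and hence a state over $B$.

\begin{Proposition}\label{universal}
There is $p_0(N,d)\ge2$ such that the following holds if $p=0$ or $p>p_0(N,d)$. There are finitely many closed subvarieties $E_0=E,E_1,\dots$ of $E$, with nonzero ideals $\fb_j\subset\cO_{E_j}$, such that the sets $E_j\setminus V(\fb_j)$ cover $E$. The complete run succeeds over every toroidal variety $B\to E_j$ on which $\fb_j$ is invertible and monomial.
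\end{Proposition}

\begin{proof}
First let $k=\overline{\mathbb Q}$. Let $E_j\subset E$ be a closed subvariety, and start the complete run over a projective resolution of $E_j$. Suppose that it fails at an ideal $A$. Finitely many submanifolds $W=V(x_1,\dots,x_s)$ of open sets, with $x_i\in A$, cover $V(A)$ and have $A|_W$ stable under relative derivations. Apply Theorem \ref{mono} to their disjoint union. Over the new base $A$ is a center, so the run can fail only at a smaller address. After finitely many repetitions we reach a projective birational morphism $B_j\to E_j$ over which the run succeeds.

Let $\fb_j$ be the product of an ideal whose blow up is $B_j$ and the ideal of the image of the boundary of $B_j$. If $\fb_j\cO_B$ is invertible and monomial, then $B\to E_j$ lifts to a morphism of toroidal varieties $B\to B_j$. So the run succeeds over $B$. Starting with $E_0=E$ and continuing with the components of the $V(\fb_j)$, we obtain the finite cover.

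We now spread out these finitely many runs. By Noetherian induction, each variety in a run is a finite union of locally closed sets, on each of which the lists arise from those of the preceding stage by one fixed sequence of operations. Success of the run is therefore expressed by finitely many data of three kinds:
\begin{itemize}
\item equalities between ideals formed by pullbacks, sums, products, the operators $\Delta_s$, and exact divisions by $e$;
\item inclusions between constructible sets, which record where these ideals vanish;
\item \'etale charts exhibiting the centers in the form $(x)+\cN$.
\end{itemize}
These data, the blow ups $B_j\to E_j$ and the cover of $E$ are defined over a finitely generated ring $\Lambda\subset\overline{\mathbb Q}$. After enlarging $\Lambda$, they remain valid over every algebraically closed field which receives a map from $\Lambda$. Indeed, the operations on ideals commute with base change, and the toric charts in Lemma \ref{charts} are defined over $\ZZ$. Every algebraically closed field of characteristic zero, or of large enough characteristic, receives such a map. Take the largest of the bounds for $c\le N$.
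\end{proof}

\begin{Proposition}\label{ideal}
Let $f:X\to Y$ be a dominant morphism of nonsingular varieties, of type $(N,d)$, and let $p=0$ or $p>p_0(N,d)$.
\begin{enumerate}
\item For each morphism $H\to Y$ from a variety, there is a nonzero ideal $\fa_H\subset\cO_H$ such that every toroidal variety $B\to H$ on which $\fa_H$ is invertible and monomial is good.
\item If $f$ is smooth over a dense open set $U$, then $\fa=\fa_Y$ can be chosen with zero set $Y\setminus U$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Goodness can be tested locally on $X$, using any embedding of $X$ in a smooth $Y$-scheme. To see this, compare two embeddings with their fiber product. Locally this reduces us to comparing an ideal $I$ on $V$ with $I+(z_1,\dots,z_r)$ on $V\times\bA^r$. The lists of the latter begin with $2r$ copies of its first entry. They continue with the lists of $I$, with the $z_i$ added to the ideals and $r$ letters $2$ prefixed to the words. By Lemma \ref{charts}(3) this description persists along the supports, with $z_i/e$ in place of $z_i$. So the two runs succeed or fail together.

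As $X$ is nonsingular, it is covered by finitely many charts of the form $V(g_1,\dots,g_c)\subset V_0$, where $V_0\subset\bA^N\times Y_0$ is affine and open, $c\le N$ is the codimension, and $\deg g_i\le d$. It suffices to construct the ideals for one chart. We then extend them over $H$ or $Y$ by taking closures of subschemes, and multiply. If a product is invertible and monomial, so is each factor.

(1) View $g$ as a morphism $Y_0\to E$. If the preimage of $Y_0$ in $H$ is nonempty, its generic point maps to some $E_j\setminus V(\fb_j)$. Take the pullback of $\fb_j$.

(2) Let $I\subset\cO(Y_0)$ be the ideal of $Y_0\setminus U$, and $J$ the ideal of $c\times c$ minors of the Jacobian matrix of $g$ with respect to the coordinates $z$ of $\bA^N$. On $V_0$ we have $I^r\subset(g)+J$ for some $r$. Let $h$ be a $c$-tuple of polynomials of degree at most $d$ with coefficients in $I^{2r+1}$. Then $h_i\in I\cdot(g)+IJ^2$. So at a point $P$ of the chart above $V(I)$ we have $(g+h)=(g+h')$ with $h_i'\in IJ^2$.

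Tougeron's implicit function theorem \cite[Lemma 5.10]{Ar} says that such an error can be absorbed: the equation $g(z+\xi)=g(z)+h'$ has a solution in the henselization of $\cO_{V_0,P}$ with entries in $IJ$. The substitution $z\mapsto z+\xi$ is an automorphism over $Y$. Thus $(g)$ and $(g+h)$ are locally isomorphic over $Y$ at $P$.

Let $\fa_0$ be the sum, over all such $h$, of the pullbacks of $\fb_0$ under $g+h:Y_0\to E$. At a point of $U$ the value of $h$ is arbitrary, so $\fa_0$ is the unit ideal there. Suppose that $\fa_0\cO_B$ is invertible and monomial. Near each point of $B$ it equals one of its summands, and the complete run for the corresponding $g+h$ succeeds there. Hence the complete run for $g$ succeeds locally at all points above $V(I)$. Above $U$ the $g_i$ are independent, and the run consists of the single step with center $(g)$. Finally, multiply the product of the ideals $\fa_0$ by the ideal of $Y\setminus U$.
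\end{proof}

\section{Principalization on the target}\label{target}

Let $f$, $U$ and $\fa$ be as in Proposition \ref{ideal}, and suppose that $\dim Y\le3$. In particular $p\ne2$. A \emph{model} is a nonsingular variety $Y'$ with SNC boundary, obtained from $Y$ by log modifications and blow ups of permissible centers lying over $Y\setminus U$. An \emph{$i$-point} lies on exactly $i$ boundary components.

\begin{Theorem}\label{principal}
There is a model on which $\fa$ is invertible and monomial.
\end{Theorem}

The proof occupies this section. We first identify the centers we may use.

\begin{Lemma}\label{allowed} Let $Y'$ be a model.
\begin{enumerate}
\item Every 0-point is permissible. If $\dim Y\ge2$, so is every 1-point.
\item Let $H\subset Y'$ be an irreducible submanifold of dimension at most two. There is a sequence of blow ups of strata, and of permissible centers lying on the strict transforms of $H$ and over $V(\fa_H)$, after which $\fa_H$ is invertible and monomial on the strict transform of $H$. The latter is then good.
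\item Let $Z$ be a center locally of the form $(y,m)$ with $m\ne0$. Suppose that on its blow up, each fiber over $V(Z)$ contains a point at which $\fa$ is invertible and monomial. Then $Z$ is permissible.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) A slice $H$ is a point, or a nonsingular curve on which the given point is a boundary point. So $\fa_H$ is invertible and monomial near that point.

(2) If $H$ is a curve, blow up the 0-points in $V(\fa_H)$. If $H$ is a surface, we can blow up any point of $V(\fa_H)$ on it, by (1) or by blowing up a stratum. So we may assume that $\fa_H$ is invertible, and that the components of $V(\fa_H)$ outside the boundary are disjoint submanifolds. Make them good by the case of curves, and blow them up. This adds them to the boundary of $H$.

(3) The fibers are projective lines, so we can take the point to be $y/m=c$ with $c\in k$. Then $\fa$ is invertible and monomial on the slice $y=cm$, near the image of this point.
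\end{proof}

If $\dim Y\le2$, the theorem is part (2) with $H=Y$. From now on $\dim Y=3$.

Call a model \emph{clean} if $\fa\cO_{Y'}$ is the product of an invertible monomial ideal and an ideal $\cJ$ which vanishes identically on no stratum. Blowing up strata makes a model clean; compare \cite{Ko}. Indeed, at each stratum expand generators of $\fa$ as $\sum F_\gamma u^\gamma$, where $u$ denotes the boundary coordinates and $F_\gamma$ is a series in the other coordinates. Make the ideal generated by the $u^\gamma$ with $F_\gamma\ne0$ invertible, and divide by it. On each new stratum, some generator then restricts to a sum of distinct characters with nonzero coefficients.

We always pass to a clean model, using Lemma \ref{smooth} first if necessary. Let $\nu(Q)$ be the order at $Q$ of the restriction of $\cJ$ to the stratum through $Q$. Orders do not decrease under restriction, so $\nu$ is upper semicontinuous. It is unchanged by blow ups of strata, since these map strata smoothly onto strata. Hence, to bound $\nu$ it suffices to bound it at the 1-points of all such blow ups.

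Let $b=\max\nu$, and let $\Sigma$ be the closed set where $\nu=b$. Assume that $b\ge1$. We must lower $b$.

\begin{Lemma}\label{order}
Blowing up a 0-point or a 1-point of $\Sigma$, or a curve in $\Sigma$ which is a submanifold, does not increase $b$.
\end{Lemma}

\begin{proof}
Above a 0-point, $\cJ$ has order $b$ along the center, and $\cJ/e^b$ restricts on each fiber to forms of degree $b$, not all zero.

Let $Q$ be a 1-point, with formal coordinates $u,t,y$ and boundary $u=0$. If the center is a curve, let it be $t=y=0$. A 1-point $Q'$ above $Q$ lies on a divisor whose valuation $w$ is monomial, with weights $(w_1,w_2,w_2)$, where $w_1,w_2$ are coprime positive integers. Its stratum is the image of $\bA^2$ or $\bA^2\setminus\{0\}$ under the map $(t,y)\mapsto(1:t:y)$ to the weighted projective plane. The new ideal $\cJ$ pulls back to the ideal generated by the initial forms of weight $w(\cJ)$, evaluated at $u=1$. These are polynomials of degree at most $w(\cJ)/w_2$. Orders do not decrease under pullback, and $\nu(Q)=b$, so
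\begin{equation}\label{weight}
\nu(Q')\le w(\cJ)/w_2\le b .
\end{equation}
\end{proof}

\begin{Lemma}\label{vertical}
Without increasing $b$, we can pass to a model on which $\Sigma$ lies in the boundary.
\end{Lemma}

\begin{proof}
Let $H$ be a surface in $\Sigma$. Then $\cJ\subset I_H^b$ and $\nu\le b$. So $H$ is a submanifold, and $\cJ=I_H^b$ near $H$. This remains so under the blow ups of Lemma \ref{allowed}(2). After these, blow up $H$. It joins the boundary, and $\cJ$ becomes the unit ideal near it.

Next consider the curves of $\Sigma$ outside the boundary. Blow up the 0-points at which their union is singular. Blowing up strata moves each branch at a boundary point to a 1-point. Let $r$ be its intersection number with the boundary. Blow up this point, and move the branch to a 1-point again. Then $r$ is replaced by its greatest common divisor with the multiplicity of the branch. If $r$ stays constant forever, then $t$ and $y$ are power series in $u$ on the branch, and so $r=1$. Thus we can make all branches transversal to the boundary. Further blow ups of 1-points separate them.

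The curves are now disjoint submanifolds. Make them good and blow them up. Finally blow up the isolated 0-points of $\Sigma$. Lemma \ref{order} applies to all these points and curves.
\end{proof}

From now on $\Sigma$ lies in the boundary. It consists of 1-points and finitely many 2-points. Completion is a regular morphism, and so preserves orders of ideals. Hence
\begin{equation}\label{formal}
\cJ\hat\cO_{Y',Q}\text{ has order less than $b$ at every prime outside the boundary.}
\end{equation}

A \emph{presentation} at $Q\in\Sigma$ consists of formal coordinates $u,t,y$, in which the boundary is $u=0$ or $ut=0$, and generators of $\cJ\hat\cO_{Y',Q}$ of the form
$$
F_0=y^b+\sum_{i=1}^ba_{0i}y^{b-i},\qquad F_l=\sum_{i=1}^ba_{li}y^{b-i}\quad(l\ge1),
$$
with all $a_{li}$ in the maximal ideal of $R=k[[u,t]]$. Presentations exist by Weierstrass preparation and division.

The \emph{polygon} $\Pi$ is the convex hull of the quadrants $v/i+\mathbb R^2_{\ge0}$, where $v$ runs over the exponents occurring in the $a_{li}$. It is nonempty by (\ref{formal}). A vertex $v$ is \emph{solvable} if it is integral, the terms of $F_0$ belonging to $v$, together with $y^b$, form $(y-cu^{v_1}t^{v_2})^b$, and no other $F_l$ has a term belonging to $v$. Translating $y$ by $cu^{v_1}t^{v_2}$ then shrinks $\Pi$ and removes $v$. Do this repeatedly, always with a solvable vertex of least degree. No lattice point is used twice, so the process converges to a presentation with no solvable vertex \cite{H2}. We call such a presentation \emph{prepared}, and write $(\alpha,\beta)$ for its vertex with least first coordinate. Note that $b!\,\beta\in\ZZ$.

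\begin{Definition}\label{term}
A point $Q\in\Sigma$ is terminal if it has a prepared presentation satisfying one of the following.
\begin{enumerate}
\item[(T1)] $\Pi$ has one vertex, and each $a_{li}$ is zero or a monomial, that is, a unit times a product of powers of boundary coordinates.
\item[(T2)] $Q$ is a 1-point, $\alpha\in\ZZ$ and $\beta<1$.
\end{enumerate}
\end{Definition}

Put $\epsilon=1/p$ if $p>0$, and $\epsilon=0$ otherwise. Thus $\epsilon\le1/3$.

Take a prepared presentation and coprime positive integers $w_1,w_2$. Make a unimodular substitution $u=e^{w_1}\chi^{j_1}$, $t=e^{w_2}\chi^{j_2}$, and put $R'=k[[e,\chi-c]]$. We require $c\ne0$, except in the case $u=e$, $t=e\chi$. Let $m\in R'$ be a unit times a power of $e$. Suppose that the $F_l/m^b$ give a presentation over $R'$ in the variable $y/m-c'$, for some $c'\in k$. Prepare it, and let $(\alpha',\beta')$ be its first vertex. Let $\delta$ be the minimum of $w_1v_1+w_2v_2$ on $\Pi$, and let $w_1h$ be the height of the face on which it is attained. Then $h\le\beta/w_1$.

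\begin{Lemma}\label{moh}
We have $\alpha'=\delta-\operatorname{ord}_em$. If $c\ne0$, then $\beta'\le h+\epsilon$, and $\beta'\le h$ when $\alpha'\notin\ZZ$. If $u=e$ and $t=e\chi$, then $\beta'\le\beta$.
\end{Lemma}

\begin{proof}
Let $g_{li}(\chi)$ be the coefficient of $e^{i\delta}$ in $a_{li}$, taken to be zero if $i\delta\notin\ZZ$. Let $G_l$ be the polynomial obtained from $F_l$ by replacing each $a_{li}$ by $g_{li}$. The $g_{li}$ are Laurent polynomials, not all zero, with exponents in $i[\gamma,\gamma+h]$ for some $\gamma$. The order of a nonzero Laurent polynomial at $c\ne0$ is at most the length of an interval containing its exponents.

All the translations of $y$ which are made have order at least $\delta$ in $e$. If $\delta\notin\ZZ$ they do not change the $G_l$. This gives the value of $\alpha'$ and the bound $\beta'\le h$.

If $\delta\in\ZZ$, they translate the variable of the $G_l$ by some $\phi\in k[[\chi-c]]$. Suppose that afterwards each coefficient of index $i$ has order at least $i\eta$. We show that $\eta\le h+\epsilon$. In particular these coefficients are not all zero, so this gives both assertions. There are three cases.

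If $G_l\ne0$ for some $l\ge1$, its leading coefficient is unchanged by translation, and $\eta\le h$.

Suppose that $G_0$ has two distinct roots. Let $j$ be the number of nonzero terms among the ordered differences of its $b$ roots. The $j$-th elementary symmetric function of these differences is nonzero and invariant under translation. It is an isobaric polynomial of weight $j$ in the $g_{0i}$. So its exponents lie in $j[\gamma,\gamma+h]$, and its order at $c$ is at least $j\eta$. Again $\eta\le h$.

In the remaining case $G_l=0$ for $l\ge1$, and $G_0=(y^q-g)^{b/q}$, where $y^q-g$ is the minimal polynomial over $k(\chi)$ of the only root. As $g^{b/q}=\pm g_{0b}$, $g$ is a Laurent polynomial with exponents in $q[\gamma,\gamma+h]$. If $q=1$, the vertices of the face would be solvable. So $q>1$ is a power of $p$, and $dg/d\chi\ne0$. Since $g-\phi^q$ has order at least $q\eta$, this derivative has order at least $q\eta-1$. Thus $\eta\le h+1/q$.

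If $u=e$ and $t=e\chi$, then $g_{li}$ is a polynomial of degree at most $i\beta$. Repeat the argument, for arbitrary $c$, with degrees in place of lengths. In the last case $dg/d\chi$ has degree at most $q\beta-1$. So $\eta\le\beta$ in all cases.
\end{proof}

\begin{Lemma}\label{finite}
After blowing up strata, all points of $\Sigma$ are terminal except for finitely many 1-points. Under further blow ups of strata, points above terminal points are terminal.
\end{Lemma}

\begin{proof}
Choose a prepared presentation at each 2-point of $\Sigma$. Blow up strata until the fan of the $(u,t)$-plane refines the normal fans of $\Pi$ and of the Newton polygons of the nonzero $a_{li}$. Each new 2-point of $\Sigma$ satisfies (T1), since its vertex is the image of an old vertex, with the same terms. Likewise (T1) passes from a 2-point to the 2-points above it. At a 1-point above a terminal 2-point, Lemma \ref{moh} applies with $h=0$. We get (T2) if $\alpha'\in\ZZ$. Otherwise no translation is needed, and we get (T1).

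It remains to show that a general point of a curve $\Gamma\subset\Sigma$ is terminal. Choose \'etale coordinates at a general point in which $\Gamma$ is $u=y=0$. Weierstrass preparation and division hold in the henselization. So we have $F_l$ with algebraic coefficients, giving presentations at all points of an \'etale open set $\Gamma_0$ of $\Gamma$. Put $\alpha=\min(\operatorname{ord}_ua_{li}/i)$, and form $G_l\in k(\Gamma_0)[y]$ from the coefficients of $u^{i\alpha}$.

If $\alpha\in\ZZ$, $G_0=(y-\phi)^b$ with $\phi\in k(\Gamma_0)$, and the other $G_l$ vanish, then translate $y$ by $u^\alpha$ times a lift of $\phi$. This raises $\alpha$. It can happen only finitely often, since otherwise $\cJ$ would have order $b$ along a formal branch outside the boundary at the generic point of $\Gamma_0$, which is excluded as in (\ref{formal}).

After this, at a general point of $\Gamma_0$ every $a_{li}$ is zero or a monomial. The only vertex is $(\alpha,0)$. It is not solvable there unless $\alpha\in\ZZ$, the $G_l$ with $l\ge1$ vanish, and $G_0=(y^q-g)^{b/q}$ with $q>1$ and $dg\ne0$. In this exceptional case, preparation at a general point gives $\beta=1/q$. So (T1) or (T2) holds.
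\end{proof}

\begin{Proposition}\label{allterminal}
Without increasing $b$, we can pass to a model on which every point with $\nu=b$ is terminal.
\end{Proposition}

\begin{proof}
Apply Lemma \ref{finite}, blow up the points which are not terminal, and repeat. If this never ends, K\"onig's lemma gives an infinite chain of nonterminal 1-points with $\nu=b$, each above the preceding one.

Let $Q,Q'$ be consecutive points, and take a prepared presentation at $Q$. By (\ref{weight}), $w(\cJ)=bw_2$, so $w(a_{li})\ge iw_2$. There are two cases.
\begin{enumerate}
\item[(A)] $w_1=w_2=1$. Then $Q'$ has coordinates $u,\ t/u-c,\ y/u-c'$.
\item[(B)] $w_1>w_2$, so $w_1\ge2$. On the curve $t/y=0$ of the stratum, $F_0/y^b$ is a nonzero polynomial of degree at most $b/w_1$ in the coordinate $u^{w_2}/y^{w_1}$. So $Q'$ is not on this curve, and it has coordinates $e,\ \chi-c,\ y/t-c'$ with $c\ne0$.
\end{enumerate}
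In both cases we are in the setting of Lemma \ref{moh}, with $m=u$ or $m=t$. This yields prepared presentations along the chain. We have $\beta'\le\beta$ in case (A), and $\beta'\le\beta/2+1/3$ in case (B).

Suppose that (B) occurs infinitely often. Then from some point on $\beta<1$. Since (T2) fails, $\alpha\notin\ZZ$ from that point on. Now $\beta'\le\beta/2$ in case (B), and so eventually $\beta=0$. Thereafter the polygon has the single nonintegral vertex $(\alpha,0)$, and no translations are made. The $a_{li}$ are simply pulled back and divided by monomials, along an infinite sequence of point blow ups of $\operatorname{Spec}R$. By embedded resolution of curves, the zero sets of the nonzero $a_{li}$ eventually form an SNC divisor with the boundary. A branch transversal to the boundary does not pass through $Q'$ in case (B). Hence the $a_{li}$ become monomials and (T1) holds, a contradiction.

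Suppose instead that only (A) occurs from some point on. At that point replace $t$ by $t-\sum c_ju^j$, so that $c=0$ at every later stage, and prepare the presentation again. Then $c'=0$, for otherwise $(1,0)$ would be a solvable vertex. The points of the polygon transform by
$$
(v_1,v_2)\mapsto(v_1+v_2-1,v_2).
$$
So the presentation stays prepared, and the same applies at every later stage. As the polygon stays in the first quadrant, all its points have $v_2\ge1$. Thus $\cJ\subset(t,y)^b$, contradicting (\ref{formal}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{principal}]
We may assume that all points of $\Sigma$ are terminal. In case (T2) we have $\alpha\ge1$, since $\nu=b$. At each point, the reduced scheme $\Sigma$ is $V(y,m)$, where $m$ is the product of those boundary coordinates in which the vertex $(\alpha,\beta)$ has a positive entry. This is clear at a 1-point. At a 2-point, a curve of $\Sigma$ in $u=0$ has the form $y=\phi(t)$, with $\cJ|_{u=0}=(y-\phi)^b$. If $\alpha=0$, this would make the vertex solvable. The same holds for $t=0$. In particular the irreducible components of $\Sigma$ are nonsingular curves.

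First let $\Gamma$ be a component along which $\cJ$ has ordinary order $b$. At each of its points, after interchanging $u$ and $t$ at 2-points if necessary, $\Gamma=V(y,u)$ and $\alpha\ge1$. Blow it up. On each fiber $F_0/e^b$ is monic of degree $b$ in $y/u$, and is a unit at $u/y=0$. So $\Gamma$ is permissible by Lemma \ref{allowed}(3), the new model is clean, and $\nu\le b$. If the vertex is $(1,0)$, then $\nu<b$ on the fiber, since the vertex is not solvable. Otherwise $\nu=b$ is possible only at $y/u=0$, where the polygon is translated by $(-1,0)$. If $\nu=b$ there, that point is terminal. Thus $\Gamma$ is replaced by at most one curve, on which $\alpha$ has dropped by one. After finitely many such blow ups no such component is left.

Now every point of $\Sigma$ satisfies (T1), with $\alpha,\beta<1$. Write $M=u^\alpha t^\beta$, and let $r\ge2$ be least such that $M^r$ has integral exponents. We blow up the center $(y,m)$ defining $\Sigma$, after first blowing up strata to make the monomial ideals $(m^b,\,a_{li}m^{b-i})$ invertible. Divide the $F_l$ by a generator of this ideal. On each fiber, one of the quotients is a nonzero polynomial in $y/m$. So the center is permissible by Lemma \ref{allowed}(3).

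Let $Q'$ be a 1-point above $Q\in\Sigma$ on a resulting clean model, and let $w$ be the valuation of its boundary component. Then $w$ is positive on the boundary coordinates at $Q$, and $w(M)<w(m)$. We check that $\nu(Q')<b$.

If $y/m$ is regular at $Q'$, then some $a_{li}m^{b-i}$ has smaller value than $m^b$. So on the line through $Q'$ along which $y/m$ varies, the new ideal $\cJ$ contains a nonzero polynomial of degree less than $b$.

Otherwise $y$ is a monomial at $Q'$, and there are three cases.
\begin{itemize}
\item If $w(y)<w(M)$, then $F_0/y^b$ is a unit and $\nu(Q')=0$.
\item If $w(y)=w(M)$, then on the part of the stratum above $Q$, $F_0/y^b$ is a nonzero polynomial of degree at most $b/r$ in $M^r/y^r$. This is a primitive character, hence a coordinate, and $\nu(Q')\le b/r$.
\item If $w(y)>w(M)$, the terms of least value have degree less than $b$ in $y$. Pull back along the orbit map through $Q'$ of the torus which scales $y$. Up to a unit, some generator becomes a nonzero polynomial of degree less than $b$.
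\end{itemize}
Hence $b$ has dropped. By induction we reach $b=0$, which proves the theorem.
\end{proof}

\section{Proof of toroidalization}\label{final}

\begin{Theorem}\label{main}
For all $N$ and $d$ there is an integer $p_0(N,d)$ with the following property. Let $k$ be an algebraically closed field whose characteristic is zero or greater than $p_0(N,d)$. Let $f:X\to Y$ be a dominant morphism of nonsingular $k$-varieties, of type $(N,d)$, with $\dim Y\le3$. Then $f$ is smooth over a dense open subset of $Y$.

For every such open set $U$, there are sequences $X_1\to X$ and $Y_1\to Y$ of blow ups of nonsingular subvarieties lying over $Y\setminus U$, such that the preimages of $Y\setminus U$ in $X_1$ and $Y_1$ are SNC divisors, and $f$ induces a morphism $X_1\to Y_1$ which is toroidal with respect to them.
\end{Theorem}

\begin{proof}
Take $p_0$ from Proposition \ref{universal}. By Proposition \ref{ideal}(1), the open set $Y\setminus V(\fa_Y)$, with empty boundary, is good. Proposition \ref{lift}, applied over this set with no blow ups, shows that $f$ is smooth there.

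Given $U$, take $\fa$ as in Proposition \ref{ideal}(2), and take a model $Y'$ as in Theorem \ref{principal}. Then $Y'$ is good, and its boundary is the preimage of $Y\setminus U$. Proposition \ref{lift} gives a log smooth morphism $X'\to Y'$. By Lemma \ref{smooth}, some log modification $Y_1$ of $Y'$ is obtained from $Y$ by blow ups of the required kind. The base change $X'_{Y_1}$ is log smooth over $Y_1$. It is a log modification of $X'$, so it is obtained from $X$ by blowing up centers. A second application of Lemma \ref{smooth} gives $X_1$, which is log \'etale over $X'_{Y_1}$. So $X_1\to Y_1$ is log smooth, that is, toroidal.
\end{proof}

\begin{Corollary}\label{flat}
For all $n$ and $d$ there is an integer $p_1(n,d)$ such that the conclusions of Theorem \ref{main} hold for $p>p_1(n,d)$ in the following situation: $f:X\to Y$ is a surjective projective morphism of nonsingular varieties with equidimensional fibers, $\dim X=n$, $\dim Y\le3$, and the generic fiber has degree at most $d$ for a relatively very ample line bundle. In particular, finite surjective morphisms of degree $d$ between nonsingular 3-folds can be toroidalized when $p$ is large in terms of $d$ alone.
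\end{Corollary}

\begin{proof}
The morphism is flat. The tangent spaces of a closed fiber have dimension at most $n$. So a general projection embeds this fiber in $\mathbb P^{2n+1}$, and embeds $X$ in $\mathbb P^{2n+1}\times Y$ over a neighborhood of its image. If $p>d$, the generic fiber is geometrically reduced: it is Cohen--Macaulay, and the multiplicity of a geometric component is a power of $p$ not exceeding $d$. Reduced equidimensional subschemes of $\mathbb P^{2n+1}$ of degree at most $d$, over algebraically closed fields, have finitely many Hilbert polynomials \cite[\S2]{Gr}. The ideal of a flat family is generated in degrees bounded in terms of the ambient dimension and the Hilbert polynomial \cite[Lecture 14]{Mu}. So $f$ has type $(2n+1,d')$, with $d'$ depending only on $n$ and $d$.
\end{proof}

\begin{Remark}\label{sharp}\rm
The map of lines $t=x^p+x^{p+1}$, recalled in \cite{C4}, is wildly ramified and has no toroidalization. It has type $(1,p+1)$. Computing $x^p$ by repeated squaring shows that it also has type $(N,2)$ with $N\le1+2\log_2p$. So $p_0$ must grow with $d$, and must grow at least exponentially with $N$.

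Now let $g=0$ be a reduced hypersurface in a nonsingular affine variety $Y$, with $p\ne2$. The nonsingular locus of $z^2=g$ has type $(1,2)$ over $Y$, and is \'etale over $U=\{g\ne0\}$. The conclusion of Theorem \ref{main} provides an embedded resolution of $g=0$. Thus the theorem cannot be extended to targets of dimension four without proving embedded resolution of all hypersurfaces in nonsingular affine 4-folds, in all characteristics beyond an absolute constant.
\end{Remark}

\end{document}
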